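\documentclass{amsart}

\usepackage[a4paper,centering,textwidth=145mm,textheight=195mm]{geometry}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\Qnr}{\Q_2^{\mathrm{nr}}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\UD}{UD}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\CH}{CH}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{corol}[prop]{Corollary}
\newtheorem*{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title[Lifting of Brauer classes and generic division algebras]{Lifting of Brauer classes and nonrationality of centers of generic division algebras}
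\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the center of the generic division algebra of degree $n$ over $\Q$ is not stably rational, nor even retract rational, when $n$ is divisible by $2^{24}$. Procesi's rationality question thus has a negative answer over $\Q$. The obstruction is carried by the Brauer class of the generic algebra: this class is not a sum of corestrictions of cyclic algebras, and it does not lift to local rings of affine spaces. In particular, the Brauer group of a discrete valuation ring containing $\Q$ need not map onto the Brauer group of its residue field. The proof uses an invariant of the degree $3$ cohomological kernel of a cyclotomic extension, with values in the Milnor $K$-theory of an imperfect residue field of characteristic $2$. The method does not apply over algebraically closed fields.
\end{abstract}

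\maketitle

Two generic $n\times n$ matrices over a field $k$ generate a division algebra $\UD_n(k)$ of degree $n$, whose center is the field of invariants
\[
  Z_n(k)=k(\Mat_n\times\Mat_n)^{\PGL_n}.
\]
Procesi asked in \cite{Pro} whether $Z_n(k)$ is rational over $k$. It is rational for $n=2$ by \cite{Pro}, for $n=3$, $4$ by work of Formanek \cite{For3,For4}, and for $n=5$ by a recent theorem of Belmans \cite{Bel}. It is stably rational for $n=7$ by Bessenrodt--Le~Bruyn \cite{BLB}. Saltman \cite{Sal84} introduced the weaker property of retract rationality, related it to the lifting of central simple algebras over local rings, and established it for $n$ prime. He also showed that over $\mathbb C$ unramified cohomology gives no obstruction in degrees $2$ and $3$, see \cite{Sal85,Sal97}. We refer to \cite[\S5]{ABGV} and \cite[\S1]{Bel} for the history of the problem. To our knowledge, no pair $(n,k)$ was known for which the answer is negative. We prove the following, where $\Qnr$ is the maximal unramified extension of $\Q_2$.

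\begin{mainthm}
Let $k$ be a subfield of $\Qnr$, for instance $k=\Q$, and let $n$ be a positive multiple of $2^{24}$.
\begin{enumerate}
\item[(a)] The field $Z_n(k)$ is not retract rational over $k$. In particular, it is not stably rational.
\item[(b)] Let $R$ be the localization at a prime ideal of a polynomial ring over $k$ in finitely many variables. If the residue field of $R$ is $Z_n(k)$, then the class of $\UD_n(k)$ is not in the image of $\Br(R)\to\Br(Z_n(k))$.
\item[(c)] The class of $\UD_n(k)$ is not a sum of corestrictions of cyclic algebras from finite extensions of $Z_n(k)$.
\item[(d)] No smooth projective model of $Z_n(k)$ is universally $\CH_0$-trivial.
\end{enumerate}
\end{mainthm}

Since $Z_n(k)$ is the function field of a hypersurface, one may take for $R$ in (b) a discrete valuation ring. No bound is imposed on the degree or the exponent of a lift in (b), or of the cyclic algebras in (c).

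Our starting point is the paper \cite{QT} of Qu\'eguiner-Mathieu and Tignol. They attach degree $3$ invariants to descent problems along quadratic and biquadratic extensions in characteristic $2$, and detect them by residue maps, in one case with values in differential $2$-forms. As a consequence, they find that the cohomological kernel of a composite extension can be larger than the sum of the kernels of its factors. We consider a more generous way of producing elements in a kernel: take a degree $2$ class over a finite extension of the base field, assume that it lies in the corresponding kernel, multiply it by a degree $1$ class, and corestrict. We show that for a suitable extension with group $\Z/2\Z\times\Z/2^m\Z$ these elements do not generate the degree $3$ kernel. The extension can be chosen cyclotomic, and a Bockstein map then turns this into a statement on Brauer groups.

Section~\ref{sec:lead} collects facts on complete discretely valued fields with residue characteristic $2$. In Section~\ref{sec:field} we build such a field $F$ for which $L=F(\mu_{2^{m+2}})$ has a purely inseparable residue extension of degree $2^{m+1}$. The invariant $\Phi$ is defined in Section~\ref{sec:Phi} on the kernel of $H^3(F,\Z/2\Z)\to H^3(L,\Z/2\Z)$. The central step is Proposition~\ref{prop:key}, which shows that $\Phi$ vanishes on the corestrictions described above. Its proof is a count of variables: a generator of $\Z/2^m\Z$ induces a nilpotent derivation that needs $m$ independent variables, and a corestriction with nonzero invariant would leave only $m-1$. Section~\ref{sec:nontriv} gives a Brauer class detected by $\Phi$, whose index is bounded independently of $m$. The Main Theorem is derived in Section~\ref{sec:generic} by specialization.

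The strategy has a model in Saltman's proof \cite{Sal82} that there is no generic cyclic extension of degree $8$ over $\Q$, which is based on Wang's counterexample \cite{Wang} at the prime $2$. In both cases the source of the obstruction is that $\Q(\mu_{2^r})/\Q$ is not cyclic for $r\geq3$. This is also the case left out of Merkurjev's description of generators of Brauer groups \cite{Mer85}, see \cite[\S3]{ABGV}. Describing a wild automorphism by its leading term is standard in ramification theory with imperfect residue fields; see for example Kato \cite{Kato87}.

If $k$ contains all roots of unity, the Merkurjev--Suslin theorem \cite{MS} shows that statement (c) fails, so our obstruction disappears. We therefore obtain nothing on Procesi's question over $\mathbb C$. The number $2^{24}$ is a rough bound for the index of one explicit class, and we do not claim that it is optimal.

\subsection*{Notation}

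For any field $E$ we let $\KK_i(E)=K^M_i(E)/2$, and we write $N_{E'/E}$ for norm maps in Milnor $K$-theory. When $E$ has characteristic $0$, we let $H^i(E)=H^i(E,\Z/2\Z)$ and write $(a)\in H^1(E)$ for the class of $a\in E^\times$. By Merkurjev's theorem \cite{Mer81}, the Galois symbol identifies $\KK_2(E)$ with $H^2(E)$. It carries norms to corestrictions, see \cite[Ch.~7]{GS}. For a quadratic extension $E'=E(\sqrt a)$, the sequence
\begin{equation}
  \label{eq:quad}
  H^i(E')\xrightarrow{\cor}H^i(E)\xrightarrow{(a)\cup}H^{i+1}(E)\xrightarrow{\res}H^{i+1}(E')
\end{equation}
is exact, see \cite[Th.~99.13]{EKM}. This notation is extended to \'etale algebras factor by factor.

For $\chi\in H^1(E,\Q/\Z)$ and $t\in E^\times$, the class of the corresponding cyclic algebra is denoted by $(\chi,t)$. For a field $F$ of characteristic $0$ and an integer $N\geq1$, we let
\[
  C_N(F)\subset\Br(F)
\]
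be the subgroup generated by the classes $\cor_{E/F}(\chi,t)$, where $E$ runs over the finite extensions of $F$, and $N\chi=0$.

Elements $a_1,\dots,a_i$ of a field $P$ of characteristic $2$ are \emph{$2$-independent} if $[P^2(a_1,\dots,a_i):P^2]=2^i$. They form a \emph{$2$-basis} if moreover $P^2(a_1,\dots,a_i)=P$. The number $i$ is then the \emph{$2$-rank} of $P$; it does not change under finite or separable algebraic extensions. Kato \cite{Kato82} proved that the differential symbol $\KK_i(P)\to\Omega^i_P$ is injective. Consequently,
\begin{equation}
  \label{eq:kato}
  \{a_1,\dots,a_i\}\neq0\text{ in }\KK_i(P)\iff a_1,\dots,a_i\text{ are $2$-independent.}
\end{equation}

\section{Leading forms}
\label{sec:lead}

In this section, $E$ is a field of characteristic $0$, complete for a discrete valuation $v$ with values in $\Q$. Its valuation ring is $\OO_E$. We assume that the residue field $\ol E$ has characteristic $2$ and finite $2$-rank $d$.

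Every $x\in E^\times$ has a \emph{leading form} $\tilde x$, of degree $v(x)$, in the graded ring $\gr(E)$ of the valuation. We have $\gr(E)=\ol E[T,T^{-1}]$, where $T$ is the leading form of a uniformizer $\varpi$. We write $\wt E=\ol E(T)$ for the field of fractions of $\gr(E)$. Its $2$-rank is $d+1$.

Let $\partial_E\colon\KK_{i+1}(E)\to\KK_i(\ol E)$ be the residue map, and let $\partial_T$ be the residue map of the $T$-adic valuation of $\wt E$. Then
\begin{equation}
  \label{eq:lead}
  \partial_E\{x_0,\dots,x_i\}=\partial_T\{\tilde x_0,\dots,\tilde x_i\},
\end{equation}
because both sides are multilinear and they agree when each $x_j$ is a unit or is equal to $\varpi$. For every finite extension $E'/E$, with no assumption on the residue extension, we have
\begin{equation}
  \label{eq:normres}
  \partial_E\circ N_{E'/E}=N_{\ol{E'}/\ol E}\circ\partial_{E'},
\end{equation}
see \cite[\S7.4]{GS}. From \eqref{eq:kato} and \eqref{eq:lead} we obtain:

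\begin{lemma}
  \label{lem:basis}
  Let $x_0,\dots,x_d\in E^\times$. If $\partial_E\{x_0,\dots,x_d\}\neq0$, then $\tilde x_0,\dots,\tilde x_d$ form a $2$-basis of $\wt E$.\qed
\end{lemma}

We next turn to derivations.

\begin{lemma}
  \label{lem:nilp}
  Let $D$ be a nilpotent derivation of a field $P$ of characteristic $2$. The least integer $r$ such that $D^r=0$ is equal to $[P:\ker D]$, and it is a power of $2$.
\end{lemma}

\begin{proof}
  The map $D$ is linear over the field $\ker D$, with a kernel of dimension $1$. Hence $\ker D^j$ has dimension $j$ for $j\leq r$. The degree is a power of $2$ since $P^2\subset\ker D$.
\end{proof}

Let $\tau$ be an automorphism of $E$ whose order $q>1$ is a power of $2$. Assume that $\tau$ preserves $v$ and acts trivially on $\ol E$. Then $\tau(T)=cT$ for some $c\in\ol E$ with $c^q=1$. So $c=1$, and $\tau$ acts trivially on $\gr(E)$. The \emph{depth} of $\tau$,
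\[
  \iota=\min\bigl\{v\bigl(\tau(x)/x-1\bigr)\mid x\in E^\times\bigr\},
\]
is therefore positive. The operator $\tau-1$ raises values by at least $\iota$, so it induces an additive map $D\colon\gr(E)\to\gr(E)$, homogeneous of degree $\iota$. Explicitly, $D(\tilde x)$ is the leading form of $\tau(x)-x$ if this element has value $v(x)+\iota$, and $D(\tilde x)=0$ otherwise.

\begin{lemma}
  \label{lem:der}
  The map $D$ extends to a nonzero derivation of $\wt E$. If $q\iota<v(2)$, then $D^q=0$.
\end{lemma}

\begin{proof}
  The map $D$ is nonzero by the definition of $\iota$. It is a derivation of $\gr(E)$ because
  \[
    \tau(xy)-xy=(\tau(x)-x)\tau(y)+x(\tau(y)-y)
  \]
  and $\tau$ is trivial on $\gr(E)$. Hence it extends to $\wt E$. Since $\tau^q=1$, we have $(\tau-1)^q\in2\Z[\tau]$, so $(\tau-1)^q$ raises values by at least $v(2)$. If $q\iota<v(2)$, it follows that $D^q$ vanishes on $\gr(E)$. As $q$ is a power of the characteristic, $D^q$ is a derivation, so it vanishes on $\wt E$.
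\end{proof}

We call $D$ the \emph{derivation attached to} $\tau$. The last lemma of this section describes norms from certain quadratic algebras.

\begin{lemma}
  \label{lem:norm}
  Let $\pi$, $g\in E$ with $v(\pi)=1\leq v(2)$ and $v(g)=0$. Consider the quadratic $E$-algebra $E[\theta]$ defined by $\theta^2-\pi\theta+g=0$, and let $u\in E$.
  \begin{enumerate}
  \item[(a)] If $\ol E$ is separably closed and $v(u)\geq2$, then $1+u$ is a norm from $E[\theta]$.
  \item[(b)] Assume $\tilde g\notin\wt E^2$. If $0<v(u)<2$ and $1+u$ is a norm from $E[\theta]$, then $\tilde u\in\wt E^2(\tilde g)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The norm of $w_0+w_1\theta$ is $w_0^2+\pi w_0w_1+gw_1^2$. In particular, the norm of $1+\pi w\theta$ is $1+\pi^2(w+gw^2)$. Under the hypotheses of (a), the equation $gw^2+w=u\pi^{-2}$ has a simple root in $\ol E$, hence a root in $E$.

  Under the hypotheses of (b), the elements $1$ and $\tilde g$ are linearly independent over $\wt E^2$. Thus, for $a$, $b\in E$ not both zero, $a^2+gb^2$ has value $2\min(v(a),v(b))$, and its leading form lies in $\wt E^2(\tilde g)$. If $1+u$ is the norm of $w_0+w_1\theta$, it follows that $w_0$, $w_1\in\OO_E$ and $\ol w_0^2+\ol g\,\ol w_1^2=1$. So $\ol w_0=1$ and $\ol w_1=0$. Let $a=w_0-1$, $b=w_1$ and $j=\min(v(a),v(b))$. Then
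  \[
    u=(a^2+gb^2)+\bigl(2a+\pi b(1+a)\bigr).
  \]
  The first summand has value $2j$ and the second has value at least $j+1$. Since $v(u)<2$ we must have $j<1$. Hence $\tilde u$ is the leading form of the first summand.
\end{proof}

\section{A cyclotomic extension with inseparable residue extension}
\label{sec:field}

From here to the end of Section~\ref{sec:nontriv}, we fix an integer $m\geq4$, we let $q=2^m$, and we denote by $\zeta$ a primitive root of unity of order $4q=2^{m+2}$. The group $G=(\Z/4q\Z)^\times$ is the direct product of the subgroups generated by
\[
  \sigma\colon\zeta\mapsto\zeta^{-1}\qquad\text{and}\qquad\gamma\colon\zeta\mapsto\zeta^5,
\]
which have order $2$ and $q$ respectively.

\begin{prop}
  \label{prop:field}
  There is a complete discretely valued field $F\supset\Qnr$, whose residue field is separably closed of characteristic $2$ and of finite $2$-rank, and there are $\pi$, $g\in F$ with $v(\pi)=1$ and $v(g)=0$, such that $v(2)>4q$ and the fields
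  \[
    L=F(\zeta)\qquad\text{and}\qquad M=F(\zeta+\zeta^{-1})
  \]
  have the following properties:
  \begin{enumerate}
  \item[(i)] $L/F$ has Galois group $G$, and $[\ol L:\ol F]=2q$, and $\ol L^2\subset\ol F$;
  \item[(ii)] $F(\sqrt{-1})=F(\theta)$ with $\theta^2-\pi\theta+g=0$, and $\ol g\notin\ol M^2$;
  \item[(iii)] $\gamma$ has depth $2$ on $M$, and the attached derivation $D_M$ of $\wt M$ satisfies $D_M^{q/2}\neq0$.
  \end{enumerate}
\end{prop}

\begin{proof}
  We construct a valued field with an action of $G$, and obtain $F$ from its fixed field.

  Choose an odd integer $s>4q$, and let $\pi^s=2$ and $k_1=\Q_2(\pi,\zeta)$. Normalize the valuation by $v(\pi)=1$. Then $v(2)=s$ and $v(1-\zeta)=s/2q>2$. As $s$ is odd, $k_1/\Q_2(\pi)$ is totally ramified with group $G$. The residue field of $k_1$ is $\Ft$, and its value group is generated by $v(\pi)$ and $v(1-\zeta)$. So each element of $k_1$ is a convergent sum of monomials $\pi^a(1-\zeta)^b$, with $a$, $b\in\Z$, whose values are pairwise distinct. For $j$ odd we have $(1-\zeta^j)/(1-\zeta)\equiv1\bmod(1-\zeta)$. Therefore
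  \begin{equation}
    \label{eq:const}
    v(\tau(c)-c)>v(c)+2\qquad\text{for all $c\in k_1^\times$ and $\tau\in G$.}
  \end{equation}

  Let $L_0=k_1(\theta,X_0,\dots,X_{q-1})$ be a rational function field. Extend the action of $G$ to $L_0$ as follows, with indices taken modulo $q$:
  \[
    \sigma(\theta)=\pi-\theta,\qquad\sigma(X_j)=X_j,\qquad\gamma(\theta)=\theta,\qquad\gamma(X_j)=X_{j+1}.
  \]
  Let $z_j=\pi^{-2j}(\gamma-1)^jX_0$ for $0\leq j\leq q$. Then $L_0=k_1(\theta,z_0,\dots,z_{q-1})$, and
  \begin{equation}
    \label{eq:z}
    \gamma(z_j)=z_j+\pi^2z_{j+1}\quad\text{for $j<q$},\qquad
    z_q=-\sum_{j=1}^{q-1}\binom qj\pi^{2j-2q}z_j.
  \end{equation}
  The second equation expresses $\gamma^q=1$. Its coefficients have positive value, since the binomial coefficients are even and $s>4q$. Hence the ring $\OO_{k_1}[\theta,z_0,\dots,z_{q-1}]$ is stable under $G$, and the Gauss valuation of $L_0$ with respect to $\theta,z_0,\dots,z_{q-1}$ is $G$-invariant. Its residue field is $\ol{L_0}=\Ft(\ol\theta,\ol z_0,\dots,\ol z_{q-1})$.

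  Let $\OO_{L_0}$ be the valuation ring. We have
  \begin{equation}
    \label{eq:shift}
    (\sigma-1)\OO_{L_0}\subset\pi\OO_{L_0}\qquad\text{and}\qquad(\gamma-1)\OO_{L_0}\subset\pi^2\OO_{L_0}.
  \end{equation}
  Indeed, these conditions hold for the variables and, by \eqref{eq:const}, for $\OO_{k_1}$; they are preserved by sums, products and inverses of units. The maximal ideal of $\OO_{L_0}$ is generated by an element of $k_1$, so \eqref{eq:const} also shows that $\pi^{-1}(\sigma-1)$ and $\pi^{-2}(\gamma-1)$ preserve it. These operators induce on $\ol{L_0}$ the derivations
  \[
    \delta_\sigma=\frac{\partial}{\partial\ol\theta}\qquad\text{and}\qquad
    \delta_\gamma=\sum_{j=0}^{q-2}\ol z_{j+1}\frac{\partial}{\partial\ol z_j}.
  \]
  The kernel of $\delta_\sigma$ is $\Ft(\ol\theta^2,\ol z_0,\dots,\ol z_{q-1})$. On this field $\delta_\gamma^q=0$ and $\delta_\gamma^{q/2}\neq0$. By Lemma~\ref{lem:nilp}, $\ol{L_0}$ has degree $2q$ over $\ker\delta_\sigma\cap\ker\delta_\gamma$. This intersection contains the residue field of $F_0=L_0^G$, and $[L_0:F_0]=2q$. Therefore $\ol{F_0}$ is equal to the intersection. Thus $[\ol{L_0}:\ol{F_0}]=2q$ and $\ol{L_0}^2\subset\ol{F_0}$, and the valuation of $F_0$ extends uniquely to $L_0$. Note that $L_0=F_0(\zeta)$, because $G$ acts faithfully on the powers of $\zeta$.

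  Complete $F_0$, take the maximal unramified extension, and let $F$ be the completion of the result. Then $F\supset\Qnr$, and $\ol F$ is a separable closure of $\ol{F_0}$. It is linearly disjoint from the purely inseparable extension $\ol{L_0}$. Hence the residue field of $L=F\cdot L_0=F(\zeta)$ contains the extension $\ol F\cdot\ol{L_0}$ of degree $2q$, and (i) follows. Moreover, $\OO_L=\OO_F\cdot\OO_{L_0}$ and $L^\times=F^\times\cdot\OO_L^\times$. So \eqref{eq:shift} holds for $\OO_L$, the derivation $\delta_\sigma$ extends to $\ol L$, and $\gamma$ has depth at least $2$ on $L$.

  The element $\theta$ is fixed by $\gamma$ but not by $\sigma$, so it generates $F(\sqrt{-1})$. Let $g=\theta(\pi-\theta)\in F$. Then $\ol g=\ol\theta^2$. Since $\delta_\sigma$ vanishes on $\ol M$ but not on $\ol\theta$, we get (ii). Finally, the $z_j$ lie in $M$. By \eqref{eq:z}, the depth of $\gamma$ on $M$ is exactly $2$, and $D_M^{q/2}(\tilde z_0)=\tilde\pi^q\tilde z_{q/2}\neq0$. This proves (iii).
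\end{proof}

We keep these fields, and make some further choices. For $0\leq j\leq m$, let $L_j\subset L$ and $M_j\subset M$ be the subfields fixed by $\gamma^{2^j}$. Thus
\[
  L_j=F(\mu_{2^{j+2}})=M_j(\theta)\qquad\text{and}\qquad[M_j:F]=2^j.
\]
By (i), these fields have the same value group as $F$, and $[\ol{M_j}:\ol{M_{j-1}}]=2$ for $j\geq1$. Choose
\begin{itemize}
\item a uniformizer $\varpi$ of $F$;
\item units $y_j\in M_j$ such that $\ol y_j\notin\ol{M_{j-1}}$, for $1\leq j\leq m$;
\item units $b_1,\dots,b_r\in F$ with $b_1=g$, such that $\ol F=\ol M^2(\ol b_1,\dots,\ol b_r)$ and $[\ol F:\ol M^2]=2^r$.
\end{itemize}
The last choice is possible because $\ol F^2\subset\ol M^2\subset\ol F$ and $\ol g\notin\ol M^2$. By construction,
\begin{equation}
  \label{eq:2basis}
  \ol y_1,\dots,\ol y_m,\ol b_1,\dots,\ol b_r\quad\text{form a $2$-basis of $\ol M$.}
\end{equation}
We let $d=m+r$ be the $2$-rank of $\ol M$.

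\section{The invariant $\Phi$}
\label{sec:Phi}

The aim of this section is to define a homomorphism on
\[
  H^3(L/F)=\ker\bigl(H^3(F)\to H^3(L)\bigr)
\]
and to prove that it vanishes on the classes built from degree $2$. We first work over $M$. Let
\[
  \Xi=\{y_3,\dots,y_m,b_1,\dots,b_r,\varpi\}\in\KK_{d-1}(M),
\]
and define
\[
  \varphi\colon\KK_2(M)\to\KK_d(\ol M),\qquad\varphi(x)=\partial_M(x\cdot\Xi).
\]

\begin{lemma}
  \label{lem:phi}
  The map $\varphi$ has the following properties:
  \begin{enumerate}
  \item[(a)] $\varphi(\gamma(x))=\varphi(x)$ for all $x\in\KK_2(M)$;
  \item[(b)] $\varphi$ vanishes on $N_{L/M}\KK_2(L)$;
  \item[(c)] $\varphi\{y_1,y_2\}\neq0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Since $\gamma$ does not change leading forms, (a) follows from \eqref{eq:lead}. For $x\in\KK_2(L)$, the projection formula and \eqref{eq:normres} give
  \[
    \varphi(N_{L/M}(x))=N_{\ol L/\ol M}\,\partial_L(x\cdot\Xi).
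  \]
  The entry $b_1=g$ of $\Xi$ has leading form $\tilde\theta^2$ in $\wt L$, so the right side vanishes by \eqref{eq:lead}. Finally, $\varphi\{y_1,y_2\}=\{\ol y_1,\dots,\ol y_m,\ol b_1,\dots,\ol b_r\}$, which is nonzero by \eqref{eq:kato} and \eqref{eq:2basis}.
\end{proof}

For a finite extension $E$ of $F$, write $E_M=E\otimes_FM$ and $E_L=E\otimes_FL$. The automorphism $\gamma$ acts on these \'etale algebras through the second factor.

\begin{prop}
  \label{prop:key}
  Let $E$ be a finite extension of $F$, and let $t\in E^\times$ and $\lambda\in E_M^\times$. If $\gamma(\lambda)/\lambda$ is a norm from $E_L$, then
  \[
    \varphi\bigl(N_{E_M/M}\{\lambda,t\}\bigr)=0.
  \]
\end{prop}

\begin{proof}
  Suppose first that $E_M$ is not a field. It is then a product of fields $E_i$, indexed by $\Z/h\Z$ for some divisor $h>1$ of $q$, and $\gamma$ maps $E_i$ onto $E_{i+1}$. Let $\lambda_i\in E_i$ be the components of $\lambda$, and let $x_i=N_{E_i/M}\{\lambda_i,t\}$. Then
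  \[
    \gamma(x_i)-x_{i+1}=N_{E_{i+1}/M}\{\gamma(\lambda_i)/\lambda_{i+1},t\}.
  \]
  The element $\gamma(\lambda_i)/\lambda_{i+1}$ is a norm from $E_{i+1}\otimes_ML$. By the projection formula and the transitivity of norms, the right side lies in $N_{L/M}\KK_2(L)$. Lemma~\ref{lem:phi} shows that $\varphi(x_i)$ does not depend on $i$. Since $h$ is even, $\varphi(\sum x_i)=0$.

  Now suppose that $E'=E_M$ is a field. By the projection formula and \eqref{eq:normres},
  \[
    \varphi\bigl(N_{E'/M}\{\lambda,t\}\bigr)=N_{\ol{E'}/\ol M}\,\partial_{E'}\bigl(\{\lambda,t\}\cdot\Xi\bigr).
  \]
  Assume that this element is not zero, and let $P=\wt{E'}$. As $\ol{E'}$ has $2$-rank $d$, Lemma~\ref{lem:basis} shows that
  \begin{equation}
    \label{eq:Pbasis}
    \tilde\lambda,\ \tilde y_3,\dots,\tilde y_m,\ \tilde t,\ \tilde b_1,\dots,\tilde b_r,\ \tilde\varpi\quad\text{form a $2$-basis of $P$.}
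  \end{equation}
  Consider the subfields
  \[
    P_0=P^2(\tilde t,\tilde b_1,\dots,\tilde b_r,\tilde\varpi)\qquad\text{and}\qquad P_1=P_0(\tilde y_3,\dots,\tilde y_m).
  \]
  By \eqref{eq:Pbasis} we have $[P:P_0]=2^{m-1}=q/2$ and $[P:P_1]=2$, and $\tilde\lambda\notin P_1$.

  The automorphism $\gamma$ of $E'$ has order $q$ and preserves the valuation. It acts trivially on $\ol{E'}$, because this field is purely inseparable over the separably closed field $\ol F$. Let $\iota$ be the depth of $\gamma$ on $E'$, and let $D$ be the attached derivation of $P$. Since $M\subset E'$ we have $\iota\leq2$, hence $q\iota<v(2)$. By Lemma~\ref{lem:der}, $D$ is nonzero and nilpotent. It vanishes on $P_0$, because $t$, $b_1,\dots,b_r$ and $\varpi$ are fixed by $\gamma$. Lemma~\ref{lem:nilp} therefore yields
  \[
    D^{q/2}=0.
  \]
  If $\iota=2$, then $D$ extends $D_M$, and this equation contradicts Proposition~\ref{prop:field}(iii). Hence $\iota<2$.

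  As $\gamma$ has depth $2$ on $M$, it follows that $D$ vanishes on $\wt M$, hence on $P_1$. Since $D\neq0$, its kernel is exactly $P_1$, and $D^2=0$ by Lemma~\ref{lem:nilp}. Thus $D(\tilde\lambda)$ is a nonzero element of $P_1$. The element $u=\gamma(\lambda)/\lambda-1$ then satisfies
  \[
    0<v(u)=\iota<2\qquad\text{and}\qquad\tilde u=D(\tilde\lambda)/\tilde\lambda\notin P_1.
  \]
  On the other hand, $1+u$ is a norm from $E_L=E'[\theta]$, and $\tilde g=\tilde b_1$ is not a square in $P$ by \eqref{eq:Pbasis}. Lemma~\ref{lem:norm}(b) gives $\tilde u\in P^2(\tilde g)\subset P_1$. This contradiction proves the proposition.
\end{proof}

Let $\omega\in H^3(L/F)$. Since $L=M(\sqrt{-1})$, the sequence \eqref{eq:quad} shows that $\omega_M=(-1)\cup x$ for some $x\in H^2(M)=\KK_2(M)$, and that $x$ is unique modulo $N_{L/M}\KK_2(L)$. By Lemma~\ref{lem:phi}(b), the element $\varphi(x)$ depends only on $\omega$.

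\begin{defn}
  The homomorphism $\Phi\colon H^3(L/F)\to\KK_d(\ol M)$ is given by
  \[
    \Phi(\omega)=\varphi(x)\qquad\text{where }\omega_M=(-1)\cup x.
  \]
\end{defn}

\begin{thm}
  \label{thm:vanish}
  Let $E$ be a finite extension of $F$, let $t\in E^\times$, and let $\xi\in H^2(E)$ be a class that vanishes over $E_L$. Then $\cor_{E/F}(\xi\cup(t))$ lies in $H^3(L/F)$, and its image under $\Phi$ is zero.
\end{thm}

\begin{proof}
  Let $\omega=\cor_{E/F}(\xi\cup(t))$. Applying \eqref{eq:quad} to the factors of $E_M$, we find $\lambda\in E_M^\times$ such that $\xi_{E_M}=(-1)\cup(\lambda)$. (On a factor containing $\sqrt{-1}$ both sides vanish, whatever $\lambda$ is.) The class $\xi_{E_M}$ is fixed by $\gamma$, so $(-1)\cup(\gamma(\lambda)/\lambda)=0$. This means that $\gamma(\lambda)/\lambda$ is a norm from $E_L$. Corestriction commutes with scalar extension, hence
  \[
    \omega_M=\cor_{E_M/M}\bigl((-1)\cup(\lambda)\cup(t)\bigr)=(-1)\cup N_{E_M/M}\{\lambda,t\}.
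  \]
  So $\omega_L=0$, and $\Phi(\omega)=0$ by Proposition~\ref{prop:key}.
\end{proof}

\subsection*{Application to Brauer classes}

For any field $E$ of characteristic $0$, let
\[
  \beta\colon\Br(E)\to H^3(E)
\]
be the connecting map of the sequence $1\to\mu_2\to\mathbb G_m\to\mathbb G_m\to1$. It commutes with restriction and corestriction, and it vanishes on $2\Br(E)$.

For $j\geq1$, let $\beta_j\colon H^1(E,\Z/2^j\Z)\to H^2(E)$ be the connecting map of
\[
  0\to\Z/2\Z\to\Z/2^{j+1}\Z\to\Z/2^j\Z\to0.
\]
The tensor product of this sequence with $\mu_{2^{j+1}}$ is $1\to\mu_2\to\mu_{2^{j+1}}\to\mu_{2^j}\to1$. Taking cup products with the Kummer class of $t\in E^\times$ in $H^1(E,\mu_{2^{j+1}})$, we get
\begin{equation}
  \label{eq:beta}
  \beta(\chi,t)=\beta_j(\chi)\cup(t)\qquad\text{for }\chi\in H^1(E,\Z/2^j\Z).
\end{equation}
Kummer theory shows that $\beta_j=0$ when $\mu_{2^{j+1}}\subset E$. For $j=1$ we have $\beta_1((a))=(a)\cup(a)=(-1)\cup(a)$. Hence, for the class $(a,b)$ of a quaternion algebra,
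\begin{equation}
  \label{eq:betaquat}
  \beta(a,b)=(-1)\cup(a)\cup(b).
\end{equation}

\begin{corol}
  \label{cor:cyclic}
  If $N$ is not divisible by $2^{m+2}$, then $\beta$ maps $C_N(F)$ into the kernel of $\Phi$.
\end{corol}

\begin{proof}
  Consider a generator $\cor_{E/F}(\chi,t)$ of $C_N(F)$. Since $\beta$ kills classes of odd order, we may assume $\chi\in H^1(E,\Z/2^{m+1}\Z)$. The class $\xi=\beta_{m+1}(\chi)$ vanishes over $E_L$ because $\mu_{2^{m+2}}\subset L$. The result follows from \eqref{eq:beta} and Theorem~\ref{thm:vanish}.
\end{proof}

\section{Nontriviality of the invariant}
\label{sec:nontriv}

By Lemma~\ref{lem:phi}(c) and \eqref{eq:betaquat}, a descent to $F$ of the quaternion algebra $(y_1,y_2)$ would be detected by $\Phi\circ\beta$. We show that this algebra descends after a correction that does not affect the invariant. The correction takes place in $L_3=F(\mu_{32})$, so its size does not depend on $m$.

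\begin{thm}
  \label{thm:local}
  There exists $\alpha\in\Br(F)$, of index dividing $2^{24}$, such that $\beta(\alpha)\in H^3(L/F)$ and $\Phi(\beta(\alpha))\neq0$. Consequently, $\alpha\notin C_N(F)$ whenever $N$ is not divisible by $2^{m+2}$.
\end{thm}

\begin{proof}
  Since $\gamma$ has depth $2$ on $M$, Lemma~\ref{lem:norm}(a) applies over $M_1$ and $M_2$. It provides $w_1\in L_1^\times$ and $w_2\in L_2^\times$ such that
  \begin{equation}
    \label{eq:w}
    w_j\,\sigma(w_j)=\gamma(y_j)/y_j\qquad\text{for $j=1$, $2$.}
  \end{equation}
  Let $\rho\in L_3$ be a primitive $32$nd root of unity, and write $(a,b)_\rho\in\Br(L_3)$ for the class of the symbol algebra of degree $32$. We use the standard relations
  \[
    \tau(a,b)_\rho=(\tau(a),\tau(b))_{\tau(\rho)},\qquad j\,(a,b)_{\rho^j}=(a,b)_\rho,\qquad16\,(a,b)_\rho=(a,b),
  \]
  for $\tau\in G$ and $j$ odd. Consider the following classes in $\Br(L_3)$:
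  \[
    S_0=(w_1,\gamma(y_2))_\rho+(y_1,w_2)_\rho,\qquad S=(1+\gamma+\gamma^2+\gamma^3)S_0.
  \]
  The four entries of $S_0$ lie in $L_2$, so they are fixed by $\gamma^4$. Moreover $\gamma^4(\rho)=\rho^{17}$, and $17^2\equiv1\bmod32$. Hence $\gamma^4S_0=17S_0$, and
  \[
    (\gamma-1)S=(\gamma^4-1)S_0=(w_1,\gamma(y_2))+(y_1,w_2).
  \]
  Apply $\cor_{L_3/M_3}$, which commutes with $\gamma$. By the projection formula and \eqref{eq:w},
  \[
    (\gamma-1)\cor_{L_3/M_3}(S)=\bigl(\gamma(y_1)/y_1,\gamma(y_2)\bigr)+\bigl(y_1,\gamma(y_2)/y_2\bigr)=(\gamma-1)(y_1,y_2).
  \]
  So $(y_1,y_2)-\cor_{L_3/M_3}(S)\in\Br(M_3)$ is invariant under the Galois group of $M_3/F$. This group is cyclic, so its third cohomology group with coefficients in $M_3^\times$ vanishes, by periodicity and Hilbert's Theorem~90. The Hochschild--Serre sequence then yields $\alpha\in\Br(F)$ such that
  \begin{equation}
    \label{eq:alpha}
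    \alpha_{M_3}=(y_1,y_2)-\cor_{L_3/M_3}(S).
  \end{equation}

  The class $S$ is a sum of classes of cyclic algebras of degree $32$. As $m\geq4$, the field $L$ contains $\mu_{64}$, so $\beta(S_L)=0$ by \eqref{eq:beta}. Since $L=L_3\otimes_{M_3}M$, equations \eqref{eq:alpha} and \eqref{eq:betaquat} give
  \[
    \beta(\alpha)_M=\beta(y_1,y_2)-\cor_{L/M}\beta(S_L)=(-1)\cup(y_1)\cup(y_2).
  \]
  Therefore $\beta(\alpha)\in H^3(L/F)$, and $\Phi(\beta(\alpha))=\varphi\{y_1,y_2\}\neq0$.

  It remains to bound the index. We have $\alpha_{L_3}=(y_1,y_2)-(1+\sigma)S$. This is an integral combination of classes $(a,b)_\rho$ in which $a$ is a $G$-conjugate of $y_1$ or of $w_1$. Now $\gamma^2$ fixes $y_1$ and $w_1$, and $\sigma$ fixes $y_1$. In view of \eqref{eq:w}, all these conjugates lie in the subgroup of $L_3^\times$ generated by
  \[
    y_1,\quad\gamma(y_1),\quad w_1,\quad\gamma(w_1).
  \]
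  Adjoining to $L_3$ a $32$nd root of each of these four elements therefore splits $\alpha$. The degree over $F$ of the resulting field divides $16\cdot32^4=2^{24}$. The last assertion of the theorem follows from Corollary~\ref{cor:cyclic}.
\end{proof}

Together with Theorem~\ref{thm:vanish}, this shows that $H^3(L/F)$ is not generated by the classes $\cor_{E/F}(\xi\cup(t))$ with $\xi$ split by $E_L$, as announced in the introduction.

\section{Generic division algebras}
\label{sec:generic}

In this section, $k$ is a subfield of $\Qnr$ and $n$ is a multiple of $2^{24}$. The integer $m$ is no longer fixed.

There is a dense open subset of $\Mat_n\times\Mat_n$ that is a $\PGL_n$-torsor over a smooth $k$-variety $U$ with function field $Z_n(k)$. This torsor defines an Azumaya algebra $\mathcal A$ of degree $n$ on $U$, with generic fiber $\UD_n(k)$. It is versal: if $U'\subset U$ is a dense open subset and $A$ is a central simple algebra of degree $n$ over a field $F\supset k$, then $A\simeq\mathcal A(u)$ for some $u\in U'(F)$. Indeed, the twist of $\Mat_n\times\Mat_n$ by $A$ is the affine space $A\times A$, in which $F$-points are dense; see \cite[Part~I, \S5]{GMS}.

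\begin{lemma}
  \label{lem:points}
  Let $U'\subset U$ be a dense open subset and let $N\geq1$. There exist a field $F\supset k$ and points $u_0$, $u_1\in U'(F)$ such that
  \[
    [\mathcal A(u_0)]\notin C_N(F)\qquad\text{and}\qquad[\mathcal A(u_1)]=0.
  \]
\end{lemma}

\begin{proof}
  Choose $m\geq4$ such that $2^{m+2}$ does not divide $N$, and take $F$ and $\alpha$ as in Theorem~\ref{thm:local}. The index of $\alpha$ divides $n$, so $\alpha$ is the class of an algebra of degree $n$. Apply versality to this algebra and to $\Mat_n(F)$.
\end{proof}

The next lemma is a well-known consequence of reciprocity; for the projective line it goes back to Faddeev.

\begin{lemma}
  \label{lem:recip}
  Let $\Gamma$ be a smooth projective connected curve over a field $F$ of characteristic $0$. Let $f\in F(\Gamma)^\times$, and let $\eta\in\Br(F(\Gamma))$ be a class with $N\eta=0$ that is unramified at the zeros and poles of $f$. Then
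  \[
    \sum_x v_x(f)\cor_{F(x)/F}\eta(x)\in C_N(F),
  \]
  where $x$ runs over these zeros and poles.
\end{lemma}

\begin{proof}
  Consider $\eta\cup(f)\in H^3(F(\Gamma),\mu_N^{\otimes2})$. The sum over all closed points of the corestrictions of its residues is zero in $H^2(F,\mu_N)$, see \cite[Prop.~2.2]{Rost}. At a zero or pole $x$ of $f$, the residue is $v_x(f)\eta(x)$, up to a sign that does not depend on $x$. At any other point it is $\pm(\partial_x\eta,f(x))$, where $\partial_x\eta\in H^1(F(x),\Z/N\Z)$ is the residue of $\eta$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
  We begin with (b). The ring $R$ is the local ring of an affine space $\A^e_k$ at the generic point of a closed subvariety $Y$ with function field $Z_n(k)$. Suppose that the class of $\UD_n(k)$ lifts to $\Br(R)$. By spreading out, we find an open subset $W\subset\A^e_k$ and an Azumaya algebra $\mathcal B$ on $W$ with the following property: $W\cap Y$ is identified with a dense open subset $U'$ of $U$, on which $\mathcal B$ and $\mathcal A$ are Brauer-equivalent. Let $N=\deg\mathcal B$, and choose $F$, $u_0$, $u_1$ as in Lemma~\ref{lem:points}. Pull back $\mathcal B$ to the line
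  \[
    T\mapsto(1-T)u_0+Tu_1
  \]
  in $\A^e_F$. We get a class $\eta\in\Br(F(T))$ with $N\eta=0$, which is unramified at $0$ and $1$ and takes there the values $[\mathcal A(u_0)]$ and $0$. Lemma~\ref{lem:recip} with $f=T/(T-1)$ gives $[\mathcal A(u_0)]\in C_N(F)$, a contradiction.

  To prove (a), suppose that $Z_n(k)$ is retract rational. This means that there are a dense open subset $U'\subset U$, an open subset $W$ of an affine space over $k$, and morphisms $U'\to W\to U'$ whose composition is the identity. The first morphism is then a closed immersion, and the pull-back of $\mathcal A$ under the second restricts to $\mathcal A$ on $U'$. This contradicts (b) for the local ring of $W$ at the generic point of $U'$. Stably rational extensions are retract rational, so (a) is proved.

  For (c), suppose that $[\UD_n(k)]\in C_N(Z_n(k))$ for some $N$, say
  \[
    [\UD_n(k)]=\sum_i\cor_{E_i/Z_n(k)}(\chi_i,t_i).
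  \]
  Over a sufficiently small dense open subset $U'\subset U$, each $E_i$ is the function field of a finite \'etale cover $U_i\to U'$, the character $\chi_i$ extends to $H^1(U_i,\Z/N\Z)$, the function $t_i$ is a unit on $U_i$, and the equation holds in $\Br(U')$. Specializing it, we obtain $[\mathcal A(u)]\in C_N(F)$ for every field $F\supset k$ and every $u\in U'(F)$. This contradicts Lemma~\ref{lem:points}.

  For (d), let $X$ be a smooth projective model of $Z_n(k)$, and let $U'$ be a dense open subset common to $X$ and $U$. Choose $F$, $u_0$, $u_1$ as in Lemma~\ref{lem:points} with $N=n$. We claim that the degree zero cycle $u_0-u_1$ is not zero in $\CH_0(X_F)$. We use the moving lemma for smooth projective varieties \cite{Bloch,Levine}: in Bloch's cycle complex of $X_F$, the cycles that meet properly the products of a given closed subset with all the faces form a quasi-isomorphic subcomplex. We apply it to the complement of $U'_F$.

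  If the claim fails, then $u_0-u_1$ is the difference of the fibers at $0$ and $1$ of a $1$-cycle on $X_F\times\A^1$ whose components meet $X_F\times\{0,1\}$ in finitely many points, all lying over $U'$. Only the components that dominate $\A^1$ contribute. Let $\Gamma$ be the smooth projective model of such a component, and let $T$ be the coordinate on $\A^1$. Since $X$ is proper, all the points of $\Gamma$ above $T=0$ and $T=1$ map to $U'$. So $\mathcal A$ defines a class in $\Br(F(\Gamma))$ that is killed by $n$ and unramified at these points. Apply Lemma~\ref{lem:recip} with $f=T/(T-1)$ and add over the components, with their multiplicities. We obtain $[\mathcal A(u_0)]-[\mathcal A(u_1)]\in C_n(F)$, contrary to the choice of $u_0$ and $u_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGV} A.~Auel, E.~Brussel, S.~Garibaldi, and U.~Vishne. Open problems on central simple algebras. \emph{Transform. Groups}, 16:219--264, 2011.

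\bibitem{Bel} P.~Belmans. The generic division algebra of degree 5 has rational center. arXiv:2612.01836, 2026.

\bibitem{BLB} C.~Bessenrodt and L.~Le~Bruyn. Stable rationality of certain $\PGL_n$-quotients. \emph{Invent. Math.}, 104:179--199, 1991.

\bibitem{Bloch} S.~Bloch. Algebraic cycles and higher $K$-theory. \emph{Adv. Math.}, 61:267--304, 1986.

\bibitem{EKM} R.~Elman, N.~Karpenko, and A.~Merkurjev. \emph{The algebraic and geometric theory of quadratic forms}. Amer. Math. Soc. Colloq. Publ. 56, 2008.

\bibitem{For3} E.~Formanek. The center of the ring of $3\times3$ generic matrices. \emph{Linear and Multilinear Algebra}, 7:203--212, 1979.

\bibitem{For4} E.~Formanek. The center of the ring of $4\times4$ generic matrices. \emph{J. Algebra}, 62:304--319, 1980.

\bibitem{GMS} S.~Garibaldi, A.~Merkurjev, and J.-P.~Serre. \emph{Cohomological invariants in Galois cohomology}. Univ. Lecture Ser. 28, Amer. Math. Soc., 2003.

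\bibitem{GS} P.~Gille and T.~Szamuely. \emph{Central simple algebras and Galois cohomology}. Cambridge University Press, 2006.

\bibitem{Kato82} K.~Kato. Symmetric bilinear forms, quadratic forms and Milnor $K$-theory in characteristic two. \emph{Invent. Math.}, 66:493--510, 1982.

\bibitem{Kato87} K.~Kato. Swan conductors with differential values. \emph{Adv. Stud. Pure Math.}, 12:315--342, 1987.

\bibitem{Levine} M.~Levine. Chow's moving lemma and $\A^1$-homotopy theory. \emph{$K$-Theory}, 37:129--209, 2006.

\bibitem{Mer81} A.~S.~Merkurjev. On the norm residue symbol of degree 2. \emph{Dokl. Akad. Nauk SSSR}, 261:542--547, 1981.

\bibitem{Mer85} A.~S.~Merkurjev. On the structure of the Brauer group of fields. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 49:828--846, 1985.

\bibitem{MS} A.~S.~Merkurjev and A.~A.~Suslin. $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 46:1011--1046, 1982.

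\bibitem{Pro} C.~Procesi. Non-commutative affine rings. \emph{Atti Accad. Naz. Lincei Mem. Cl. Sci. Fis. Mat. Natur. Sez. I (8)}, 8:237--255, 1967.

\bibitem{QT} A.~Qu\'eguiner-Mathieu and J.-P.~Tignol. Descent and decomposability of algebras of exponent 2 in characteristic 2. arXiv:2610.40673, 2026.

\bibitem{Rost} M.~Rost. Chow groups with coefficients. \emph{Doc. Math.}, 1:319--393, 1996.

\bibitem{Sal82} D.~J.~Saltman. Generic Galois extensions and problems in field theory. \emph{Adv. Math.}, 43:250--283, 1982.

\bibitem{Sal84} D.~J.~Saltman. Retract rational fields and cyclic Galois extensions. \emph{Israel J. Math.}, 47:165--215, 1984.

\bibitem{Sal85} D.~J.~Saltman. The Brauer group and the center of generic matrices. \emph{J. Algebra}, 97:53--67, 1985.

\bibitem{Sal97} D.~J.~Saltman. $H^3$ and generic matrices. \emph{J. Algebra}, 195:387--422, 1997.

\bibitem{Wang} S.~Wang. A counter-example to Grunwald's theorem. \emph{Ann. of Math. (2)}, 49:1008--1009, 1948.

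\end{thebibliography}

\end{document}
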